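\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\G}{\mathbf{G}}
\newcommand{\tG}{\widetilde{\mathbf{G}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CE}{\mathcal{CE}}
\newcommand{\se}{\subseteq}
\DeclareMathOperator{\Comm}{Comm}

\begin{document}

\title{Coarse equivalences of $S$-arithmetic groups\\ with $S$ infinite}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the quasi-isometric rigidity of non-cocompact $S$-arithmetic lattices to infinite sets of valuations $S$, over every global field $K$. If $\G$ is a $K$-isotropic absolutely simple group, then every coarse equivalence of $\G(\OO_S)$ is a finite distance from a commensurator, and every countable group coarsely equivalent to $\G(\OO_S)$ is isomorphic to it up to finite groups. This includes groups of rational points such as $\mathbf{SL_n}(\mathbb{Q})$. We also classify the anisotropic groups up to coarse equivalence.
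\end{abstract}

\section{Introduction}

Let $K$ be a global field of any characteristic. We write $V_K$ for its set of valuations up to equivalence, and $V_K^\infty$ for the archimedean ones. The letter $S$ stands for a nonempty set with $V_K^\infty\se S\se V_K$, \emph{which may be infinite}, and $\OO_S$ is the ring of $S$-integers. Thus $\OO_S=K$ when $S=V_K$. Let $\G$ be a connected absolutely simple $K$-group of adjoint type, with simply connected cover $\pi:\tG\to\G$.

\subsection{$S$-arithmetic groups}

We call a group $\Gamma\le\G(K)$ \emph{$S$-arithmetic} if it contains a finite index subgroup of $\pi(\tG(\OO_S))$ and has a finite index subgroup contained in $\G(\OO_S)$. For finite $S$ these groups are all commensurable. For infinite $S$ they need not be, as $\mathrm{PSL}_2(\mathbb{Q})$ and $\mathbf{PGL_2}(\mathbb{Q})$ show. Up to a finite kernel, the definition covers the $\OO_S$-points of every group that is centrally isogenous to $\G$.

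\subsection{Coarse equivalences}

A function $\phi:\Lambda\to\Gamma$ between countable groups is \emph{controlled} if
$$\{\,\phi(x)^{-1}\phi(xs)\mid x\in\Lambda\,\}$$
is finite for every $s\in\Lambda$. Two functions are \emph{equivalent}, written $\phi\sim\psi$, if $\phi(x)^{-1}\psi(x)$ takes finitely many values. This says that they are a finite distance apart in any proper left-invariant metric on $\Gamma$.

A \emph{coarse equivalence} is a controlled function that has a controlled inverse up to $\sim$. The classes of coarse equivalences $\Gamma\to\Gamma$ form a group $\CE(\Gamma)$. For finitely generated groups, coarse equivalences are the same as quasi-isometries, so $\CE(\Gamma)$ is the quasi-isometry group $\mathcal{QI}(\Gamma)$; see \cite{CH}.

\subsection{Commensurators}

A \emph{commensurator} of $\Gamma$ is an isomorphism between two of its finite index subgroups. Identifying those that agree on a finite index subgroup gives a group $\Comm(\Gamma)$. The natural homomorphism $\Comm(\Gamma)\to\CE(\Gamma)$ is injective, because $x^{-1}\alpha(x)=y^{-1}\alpha(y)$ implies that $\alpha$ fixes $yx^{-1}$.

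\subsection{Main result}

\begin{thm}\label{t:a}
Suppose $K$ is a global field, $\G$ is $K$-isotropic, $S$ is infinite, and $\Gamma\le\G(K)$ is $S$-arithmetic. Then the natural map is an isomorphism
$$\Comm(\Gamma)\cong\CE(\Gamma).$$
More generally, let $\Lambda$ be any countable group and $\phi:\Lambda\to\Gamma$ a coarse equivalence. Then the restriction of $\phi$ to some finite index subgroup of $\Lambda$ is equivalent to a homomorphism with finite kernel and finite index image.
\end{thm}

For example, $\mathrm{PSL}_n(\mathbb{Q})$ is infinite and simple, so its commensurators are its automorphisms. Hence
$$\CE(\mathbf{SL_2}(\mathbb{Q}))\cong\mathbf{PGL_2}(\mathbb{Q})\quad\text{and}\quad\CE(\mathbf{SL_n}(\mathbb{Q}))\cong\mathbf{PGL_n}(\mathbb{Q})\rtimes\mathbb{Z}/2\mathbb{Z}$$
for $n\ge3$. It also follows that $\mathbf{SL_2}(\mathbb{Q})$ and $\mathbf{PGL_2}(\mathbb{Q})$ are not coarsely equivalent.

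The closest earlier result is Wortman's theorem \cite{W2} that quasi-isometries of $\G(\OO_S)$ are equivalent to commensurators when $K$ is a number field, $\mathrm{rank}_K(\G)=1$, and $S\ne V_K^\infty$ is finite. To our knowledge no case with $S$ infinite was known. Groups that are not finitely generated can be very flexible: a countable abelian group is determined up to coarse equivalence by its asymptotic dimension and by whether it is finitely generated \cite{BHZ}.

Theorem~\ref{t:a} is not a formal limit of the results for finite $S$. A coarse equivalence of $\mathbf{SL_2}(\mathbb{Q})$ sends $\mathbf{SL_2}(\mathbb{Z}[1/2])$ into a coset of some $\mathbf{SL_2}(\mathbb{Z}[1/m])$, but this gives only an embedding into a lattice of possibly much larger rank. Our proof makes no use of the rigidity theorems for finite $S$.

\subsection{Arbitrary sets of valuations of a number field}

Theorem 1.5.1 of \cite{W2} settles all finite $S$ over number fields. It combines the theorem quoted above with work of Schwartz, Farb--Schwartz, Eskin, Farb, Taback, and Wortman (\cite{S1}, \cite{FS}, \cite{S2}, \cite{Es}, \cite{Fa}, \cite{Ta}, \cite{W1}). Adding Theorem~\ref{t:a} removes its finiteness hypothesis.

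\begin{thm}\label{t:b}
Suppose $K$ is a number field, $\G$ is $K$-isotropic, and $S$ is any set of valuations containing $V_K^\infty$. Unless $\OO_S=\mathbb{Z}$ and $\G\cong\mathbf{PGL_2}$, we have
$$\CE(\G(\OO_S))\cong\Comm(\G(\OO_S)).$$
\end{thm}

We prove nothing new about function fields with $S$ finite. For that case see \cite{W1} and Wortman's appendix to \cite{EM}.

\subsection{Anisotropic groups}

Let $\mathbf{H}$ be a second adjoint absolutely simple group over a global field $K'$, and let $T$ be a set of valuations of $K'$ containing the archimedean ones. We write $X_v$ and $Y_w$ for the symmetric spaces or Euclidean buildings of $\G(K_v)$ and $\mathbf{H}(K'_w)$. The next theorem completes the coarse classification for infinite sets of valuations.

\begin{thm}\label{t:c}
Suppose $\G$ and $\mathbf{H}$ are anisotropic over $K$ and $K'$, and that $S$ and $T$ are infinite. An $S$-arithmetic group $\Gamma\le\G(K)$ is coarsely equivalent to a $T$-arithmetic group $\Lambda\le\mathbf{H}(K')$ if and only if there is a bijection
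$$\tau:\{v\in S\mid X_v\text{ is unbounded}\}\to\{w\in T\mid Y_w\text{ is unbounded}\}$$
such that $X_v$ is quasi-isometric to $Y_{\tau(v)}$ for each $v$.
\end{thm}

For instance, $\mathbf{SO_3}(\mathbb{Q})$ is coarsely equivalent to the projective unit group of every quaternion division algebra over $\mathbb{F}_p(t)$.

\subsection{Outline of the proof and the paper}

The first step is to show that a coarse equivalence permutes all but finitely many of the factors $X_v$. To do this we divide $\Gamma$ by an $I$-arithmetic subgroup with $I$ finite. The quotient is coarsely a restricted product of buildings, with no horoballs removed. The second step shows that the finitely many remaining factors are preserved as a block.

Isotropy enters in the third step. Suppose a coarse equivalence fixes a large finite set. The product formula gives a gap: on a suitable subset of $\Gamma$, each point is moved either a small distance or a very large one. A connectedness argument excludes the second possibility, and it follows that the map is equivalent to the identity. Theorem~\ref{t:a} then comes from the pigeonhole principle.

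Section~\ref{s:2} proves the theorems assuming two geometric statements, whose proofs occupy Section~\ref{s:3}. The idea of restricting a map to cosets of smaller arithmetic groups comes from \cite{W2}. The use of local homology in asymptotic cones is due to Kleiner--Leeb \cite{KL}, and we return from the cones as Kapovich--Kleiner--Leeb do \cite{KKL}. Random flats were used to avoid the cusps by Eskin \cite{Es}, and in asymptotic cones by Dru\c{t}u \cite{Dr}.

\section{Proof of Theorems~\ref{t:a} and~\ref{t:c}}\label{s:2}

From now on $S$ is infinite. We assume that $\G$ is $K$-isotropic only where we say so.

\subsection{Geometric models}

Put $G_v=\G(K_v)$ and $G_v^+=\pi(\tG(K_v))$. Both act properly and cocompactly on $X_v$. Choose points $o_v\in X_v$, with stabilizers $U_v\le G_v$. For nonarchimedean $v$ we take $o_v$ to be a special vertex, and for almost all $v$ we take the vertex whose stabilizers are $\G(\OO_v)$ and $\tG(\OO_v)$; see \cite{Ti}. Let
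$$\Gamma^{\max}=\{\,g\in\G(K)\mid g\in U_v\text{ for all }v\notin S\,\},\qquad\Gamma^{\min}=\Gamma^{\max}\cap\pi(\tG(K)).$$
Replacing $\Gamma$ by the commensurable group $(\Gamma\cap\Gamma^{\max})\Gamma^{\min}$, we may assume that $\Gamma^{\min}\le\Gamma\le\Gamma^{\max}$.

For nonarchimedean $v$, let $q_v$ be the order of the residue field. Scale $X_v$ so that distinct points of $G_vo_v$ are at least $q_v$ apart. For $I\se S$ we set
$$d_v(x,y)=d(xo_v,yo_v),\qquad d_I=\sum_{v\in I}d_v,\qquad\Gamma_I=\{\,x\in\Gamma\mid d_{S-I}(1,x)=0\,\}.$$
Then $d=d_S$ is a left-invariant pseudometric on $\Gamma$ with finite balls. For finite $I$ we write $X_I$, $G_I$, and $G_I^+$ for the products over $v\in I$.

A finite set $I\se S$ is \emph{large} if it contains $V_K^\infty$, all of the finitely many $v\in S$ with $G_v$ compact, and at least two $v$ with $G_v$ noncompact. In that case $\Gamma_I$ is commensurable with $\G(\OO_I)$ \cite[I.3]{Ma}. It is finitely generated and nonamenable, and its word metric is quasi-isometric to $d_I$ by Lubotzky--Mozes--Raghunathan \cite{LMR}.

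We use strong approximation for $\tG$ (\cite[II.6]{Ma}, \cite{Pr}) in the following form.

\begin{quote}
(SA) Let $u\in S$ with $G_u$ noncompact, let $J\se S-\{u\}$ be finite, and let $k_v\in G_v^+$ for $v\in J$. There are elements of $\Gamma^{\min}$ that are arbitrarily close to $k_v$ for all $v\in J$, and that lie in $U_v$ for all nonarchimedean $v\notin J\cup\{u\}$.
\end{quote}

In particular, if $I$ is large and $J\se S-I$ is finite and nonempty, then $\Gamma_{I\cup J}$ has coarsely dense orbits in $X_I$ and in $X_J$.

\subsection{Uniform families}

We begin with an argument of Whyte \cite{Wh}.

\begin{lemma}\label{l:bij}
Every coarse equivalence $\phi:\Lambda\to\Gamma$ from a countable group is equivalent to a bijection.
\end{lemma}

\begin{proof}
For some $k$, both $\phi$ and a coarse inverse $\psi$ are at most $k$-to-one. As $\Gamma$ is nonamenable, there is a finite $F\se\Gamma$ with $|BF|\ge k|B|$ for all finite $B\se\Gamma$. Hall's marriage theorem gives an injection sending each $\lambda\in\Lambda$ into $\phi(\lambda)F$, and an injection sending each $x\in\Gamma$ into $\psi(xF)$. The Schr\"oder--Bernstein bijection agrees at each point with the first injection or with the inverse of the second. So it is equivalent to $\phi$.
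\end{proof}

A family $\Q$ of bijections between two groups is \emph{uniform} if for each $s$ the elements $\phi(x)^{-1}\phi(xs)$ form a finite set as both $x$ and $\phi\in\Q$ vary, and if the same holds for the inverses. Uniformity survives composing on either side with arbitrary left translations.

The next two statements are proved in Section~\ref{s:3}. In the first, $\Lambda\le\mathbf{H}(K')$ is $T$-arithmetic with $T$ infinite, and we use the same conventions for $\Lambda$ as for $\Gamma$.

\begin{prop}\label{p:factor}
Let $\Q$ be a uniform family of bijections $\Gamma\to\Lambda$. For all but finitely many $v\in S$, there are a finite set $T(v)\se T$ and a constant $L_v$ with the following property. For each $\phi\in\Q$ there is some $w\in T(v)$ such that for all $x,y\in\Gamma$,
\begin{equation}\label{e:match}
L_v^{-1}d_v(x,y)-L_v\le d_w(\phi(x),\phi(y))\le L_vd_v(x,y)+L_v.
\end{equation}
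\end{prop}

\begin{lemma}\label{l:holes}
Suppose $\G$ is $K$-isotropic and $I$ is large. For all $L$ and $r$ there is a constant $D$ with the following property. Let $h$ and $h'$ be $(L,L)$ quasi-isometric embeddings of two cosets $(x\Gamma_I,d_I)$ and $(x'\Gamma_I,d_I)$ into $X_I$. If
$$\lambda(t)=\sup\{\,d(h(z),h'(z'))\mid d_I(z,z')\le t\,\}$$
is less than $\infty$ for every $t$, then $\lambda(r)\le D$.
\end{lemma}

\subsection{A consequence of the product formula}

The next lemma says that a large change in some of the coordinates takes a suitable point of $\Gamma$ far into a cusp.

\begin{lemma}\label{l:cusp}
Suppose $\G$ is $K$-isotropic, $A\se S$, $u\in S-A$, and $D\ge0$. There is a constant $D'$ with the following property. If $g\in\Gamma$ and $d_A(1,g)>D'$, then there is some $z\in\Gamma$ with $d_{S-\{u\}}(1,z)\le1$ such that no $y\in\Gamma$ satisfies
\begin{equation}\label{e:y}
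d_A(y,g)\le D\quad\text{and}\quad d_{S-A}(y,z)\le D.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathbf{P}$ be a proper $K$-parabolic subgroup, and let $\mathfrak{n}$ be the Lie algebra of its unipotent radical. Choose a nonzero $K$-rational vector $e$ in the line $\bigwedge^{\dim\mathfrak{n}}\mathfrak{n}\se\bigwedge^{\dim\mathfrak{n}}\mathfrak{g}=V$. The group $\mathbf{P}$ acts on this line by a character $\chi$.

Normalize absolute values so that the product formula holds. For each $v\in V_K$ choose a $U_v$-invariant norm on $V\otimes K_v$ (the square of a norm if $v$ is complex). For almost all $v$ we take the maximum norm in a fixed $K$-basis. Put
$$\beta_v(h)=\log\|h^{-1}e\|_v-\log\|e\|_v .$$
Applying the product formula to a nonzero coordinate of $h^{-1}e$ gives a constant $c_0$ with
\begin{equation}\label{e:prod}
\sum_{v\in S}\beta_v(h)\ge-c_0\quad\text{for all }h\in\Gamma.
\end{equation}
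Also, $|\beta_v(h)-\beta_v(h')|$ is bounded in terms of $v$ and $d_v(h,h')$, and it vanishes if $d_v(h,h')=0$. By our scaling of the metrics, a bound on $\sum_vd_v(h_v,h'_v)$ therefore gives a bound on $\sum_v|\beta_v(h_v)-\beta_v(h'_v)|$, for any $h_v,h_v'\in G_v$.

For each $v$, choose a minimal $K_v$-parabolic subgroup of $\mathbf{P}$, and in it a maximal $K_v$-split torus whose flat contains $o_v$. Let $g\in\Gamma$, and let $B$ be the finite set of $v\in A$ with $g\notin U_v$. The group $U_v\cap G_v^+$ is transitive on the Weyl chambers based at $o_v$. So for $v\in B$ the Cartan decomposition \cite[3.3]{Ti} gives
$$go_v=k_vt_vo_v,$$
where $k_v\in U_v\cap G_v^+$, and $t_v\in\mathbf{P}(K_v)$ centralizes the torus and is dominant. The function $\log|\chi|_v$ is a sum of positive roots that includes the highest root, and the relative root system is irreducible. Hence
$$\log|\chi(t_v)|_v\ge c_vd_v(1,g)>0$$
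for a constant $c_v>0$. If $v$ is nonarchimedean, then also $\log|\chi(t_v)|_v\ge\log q_v$, since $\chi(t_v)\in K_v^\times$. Put $t_v=1$ for $v\notin B$.

Use (SA) to approximate $k_v$ for $v\in B$, and to approximate $1$ at the archimedean $v\notin B\cup\{u\}$. We obtain $z\in\Gamma$ with $d_{S-\{u\}}(1,z)\le1$ and $\sum_{v\in A}d_v(z^{-1}g,t_v)\le1$. If $y$ satisfies \eqref{e:y}, then
$$\sum_{v\in S}d_v(z^{-1}y,t_v)\le2D+1.$$
Since $\beta_v(t_v)=-\log|\chi(t_v)|_v$, inequality \eqref{e:prod} for $h=z^{-1}y$ bounds the sum $\sum_{v\in B}\log|\chi(t_v)|_v$ independently of $g$. This confines $B$ to a fixed finite set and bounds each $d_v(1,g)$ with $v\in B$. So $d_A(1,g)$ is at most a constant $D'$.
\end{proof}

\subsection{The identity is isolated}

\begin{prop}\label{p:iso}
Suppose $\G$ is $K$-isotropic, and let $\Q$ be a uniform family of bijections $\Gamma\to\Gamma$. There is a finite set $F\se\Gamma$ such that every $\theta\in\Q$ fixing $F$ pointwise is equivalent to the identity.
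\end{prop}

\begin{proof}
We build $F$ in Steps 1 and 3. Throughout, $\theta\in\Q$ fixes the part of $F$ built so far, and no constant depends on $\theta$.

\medskip\noindent\emph{Step 1: $\theta$ splits as a product.} Choose a large set $I$ containing the exceptional valuations of Proposition~\ref{p:factor}. Fix $v\in S-I$ and put $I'=I\cup\{v\}$. As $\Gamma_{I'}$ is finitely generated, there is a finite $J\supseteq I'$ with $\theta(x\Gamma_{I'})\se\theta(x)\Gamma_J$ for all $x\in\Gamma$ and $\theta\in\Q$.

For each $w\in J-I$ and $w'\in T(w)-\{w\}$, (SA) gives an $x\in\Gamma$ with $d_{w'}(1,x)\le1$ and $d_w(1,x)>L_w(L_w+1)$. Put these elements and $1$ into $F$. Then Proposition~\ref{p:factor} can only pair $w$ with itself, so
\begin{equation}\label{e:lip}
d_w(\theta(x),\theta(y))\le L_wd_w(x,y)+L_w\quad\text{for }w\in J-I.
\end{equation}
Hence there is a constant $C$ such that for all $x\in\Gamma$,
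\begin{align}
d_{S-I}(\theta(x),\theta(xz))&\le C\quad\text{if }z\in\Gamma_I,\label{e:tail}\\
d_{S-I'}(\theta(x),\theta(xz))&\le C\quad\text{if }z\in\Gamma_{I'}.\label{e:tail2}
\end{align}

On each coset $x\Gamma_I$, the map $\theta$ followed by the orbit map to $X_I$ is a quasi-isometric embedding for $d_I$, with uniform constants. The upper bound follows from uniformity and \cite{LMR} for $\Gamma_I$. The lower bound follows from \eqref{e:tail}, from \cite{LMR} for $\Gamma_J$, and from the uniformity of the inverses.

Any two of these embeddings satisfy the hypothesis of Lemma~\ref{l:holes}, because $d(z,z')=d_I(z,z')+d_{S-I}(x,x')$ for $z\in x\Gamma_I$ and $z'\in x'\Gamma_I$. So for each $r$ there is a constant $D_r$ such that for all $x,y\in\Gamma$,
\begin{equation}\label{e:head}
d_I(x,y)\le r\quad\text{implies}\quad d_I(\theta(x),\theta(y))\le D_r.
\end{equation}

\medskip\noindent\emph{Step 2: paths that stay bounded in $X_I$.} Let $W=\{x\in\Gamma^{\min}\mid d_I(1,x)\le1\}$. We claim that there is a finite $\Delta\se\Gamma^{\min}$ such that every point of $G_v^+o_v$ equals $x_no_v$ for some sequence $1=x_0,\dots,x_n$ in $W$ with $x_i^{-1}x_{i+1}\in\Delta$.

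Choose $R$ so that any two points of $G_v^+o_v$ are joined by a chain in that set with steps of length at most $R$. Consider the pairs $(k,b)\in G_I^+\times G_v^+o_v$ with $d_I(1,k)\le1$ and $d(o_v,b)\le R$. By (SA) with $u\notin I'$, each pair admits an $s\in\Gamma^{\min}$ with $d_I(s,k)<1$ and $so_v=b$. By compactness, a finite set $\Delta$ of such $s$ serves for all pairs.

Now let $x\in W$, and let $a\in G_v^+o_v$ be within $R$ of $xo_v$. The pair $(x^{-1},x^{-1}a)$ yields an $s\in\Delta$ with $xs\in W$ and $xso_v=a$. The claim follows.

\medskip\noindent\emph{Step 3: a gap in the displacement.} Let $D=\max\{C,D_1+1\}$. Apply Lemma~\ref{l:cusp} with $A=S-I$ and some $u\in I$ to obtain $D'$. By uniformity there is a constant $M$ such that for $s\in\Delta$,
\begin{equation}\label{e:step}
d(x,\theta(x))\le D+D'\quad\text{implies}\quad d(xs,\theta(xs))\le M.
\end{equation}
Only finitely many $g\in\Gamma$ satisfy $d(1,g)\le M$ and $d_{S-I}(1,g)>D'$. For each of them, Lemma~\ref{l:cusp} supplies an element $z_g$, which lies in $\Gamma_I$. Choose $R'\ge1$ with $R'\ge1+d_I(1,z_g)$ for all these $g$. Enlarge $F$ so that each $x\in\Gamma$ with $d_I(1,x)\le R'$ is within $d_I$-distance $1$ of $F$. By \eqref{e:head},
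\begin{equation}\label{e:ball}
d_I(1,x)\le R'\quad\text{implies}\quad d_I(x,\theta(x))\le D.
\end{equation}

We claim that if $x\in W$ and $d(x,\theta(x))\le M$, then $d(x,\theta(x))\le D+D'$. Put $g=x^{-1}\theta(x)$. We have $d_I(1,g)\le D$ by \eqref{e:ball}. If $d_{S-I}(1,g)>D'$, let $y=x^{-1}\theta(xz_g)$. Then $d_{S-I}(y,g)\le D$ by \eqref{e:tail}, and $d_I(y,z_g)\le D$ by \eqref{e:ball}. This contradicts the choice of $z_g$, and proves the claim.

Since $\theta(1)=1$, the claim and \eqref{e:step} show by induction that $d(x_i,\theta(x_i))\le D+D'$ along every sequence from Step 2. The set $G_v^+o_v$ is coarsely dense in $X_v$. So \eqref{e:lip} implies that $d_v(x,\theta(x))$ is bounded on all of $\Gamma$.

\medskip\noindent\emph{Step 4: the displacement is bounded.} By Step 3 and \eqref{e:tail2}, the function $d_{S-I}(x,\theta(x))$ is bounded on $\Gamma_{I'}$.

Let $x\in\Gamma_{I'}$ and $g=x^{-1}\theta(x)$. Any $z\in\Gamma$ with $d_{S-\{v\}}(1,z)\le1$ lies in $\Gamma_{I'}$. For $y=x^{-1}\theta(xz)$, it follows that $d_{S-I}(y,z)$ is bounded, while $d_I(y,g)\le D_1$ by \eqref{e:head}. Lemma~\ref{l:cusp} with $A=I$ and $u=v$ now bounds $d_I(1,g)$. Thus $d_I(x,\theta(x))$ is bounded on $\Gamma_{I'}$. The orbit of $\Gamma_{I'}$ is coarsely dense in $X_I$, so by \eqref{e:head} this function is bounded on $\Gamma$.

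Finally, let $x\in\Gamma$ be arbitrary and put $g=x^{-1}\theta(x)$. For $z\in\Gamma_I$ and $y=x^{-1}\theta(xz)$, we have just bounded $d_I(y,z)$, and \eqref{e:tail} bounds $d_{S-I}(y,g)$. Lemma~\ref{l:cusp} with $A=S-I$ bounds $d_{S-I}(1,g)$. Hence $d(x,\theta(x))$ is bounded.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{t:a}}

By Lemma~\ref{l:bij} we may assume that $\phi:\Lambda\to\Gamma$ is a bijection. For $\lambda\in\Lambda$ let $\phi_\lambda(z)=\phi(\lambda)^{-1}\phi(\lambda z)$. The maps $\phi_\lambda\circ\phi_\mu^{-1}$ form a uniform family. Let $F$ be the set that Proposition~\ref{p:iso} assigns to it.

The maps $\phi_\lambda^{-1}$ have only finitely many restrictions to $F$. If $\phi_\lambda^{-1}$ and $\phi_\mu^{-1}$ agree on $F$, then $\phi_\lambda\sim\phi_\mu$. So there are $\mu_1,\dots,\mu_k\in\Lambda$ such that each $\phi_\lambda$ is equivalent to some $\phi_{\mu_i}$.

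Identify group elements with left translations. Let $\Lambda'$ be the group of those $\nu\in\Lambda$ for which $\phi\circ\nu\sim\rho(\nu)\circ\phi$ for some $\rho(\nu)\in\Gamma$. Finite index subgroups of $\Gamma$ are Zariski dense and $\G$ has trivial center, so nontrivial conjugacy classes in $\Gamma$ are infinite. Thus no nontrivial left translation is equivalent to the identity. It follows that $\rho(\nu)$ is unique and that $\rho:\Lambda'\to\Gamma$ is a homomorphism.

The relation $\phi_\lambda\sim\phi_{\mu_i}$ says that
$$\lambda\mu_i^{-1}\in\Lambda'\quad\text{and}\quad\rho(\lambda\mu_i^{-1})=\phi(\lambda)\phi(\mu_i)^{-1}.$$
So $\Lambda'$ has finite index. If $\lambda\in\Lambda'$, then $\mu_i\in\Lambda'$ and $\rho(\lambda)^{-1}\phi(\lambda)=\rho(\mu_i)^{-1}\phi(\mu_i)$. Hence $\rho\sim\phi|_{\Lambda'}$. In particular $\rho$ is a coarse equivalence, so it has finite kernel and finite index image.

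If $\Lambda=\Gamma$, the elements of the kernel have finite conjugacy classes. Then $\rho$ is injective, and is a commensurator. \qed

\subsection{Proof of Theorem~\ref{t:c}}

Let $\phi:\Gamma\to\Lambda$ be a bijective coarse equivalence. Pair $v$ with $w$ if $X_v$ and $Y_w$ are unbounded and \eqref{e:match} holds for some constant. By (SA), each valuation has at most one partner, and partners have quasi-isometric spaces. By Proposition~\ref{p:factor} for $\phi$ and $\phi^{-1}$, the pairing restricts to a bijection $S-I\to T-J$ for some large sets $I$ and $J$.

The set $\phi(\Gamma_I)$ lies in a coset of a finitely generated group, and it is $d_w$-bounded for each $w\notin J$. So it lies in finitely many cosets of $\Lambda_J$. As $\Lambda$ commensurates $\Lambda_J$, it lies in a bounded neighborhood of $\Lambda_J$. By symmetry $\Gamma_I$ and $\Lambda_J$ are quasi-isometric. These lattices are cocompact, so $X_I$ and $Y_J$ are quasi-isometric. Theorem 1.1.2 of \cite{KL} pairs their unbounded factors by quasi-isometries, which completes the definition of $\tau$.

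For the converse, fix a large $I$ and put $N_v=G_v^+o_v$ for $v\in S-I$. We write $\prod'$ for the set of tuples that equal the base point in almost all coordinates. A set of pairs of tuples is at bounded distance exactly when they differ only in a fixed finite set of coordinates, and by a bounded amount. So a product of bilipschitz bijections that preserve base points is a coarse equivalence. By \cite{Wh}, quasi-isometric nonamenable uniformly discrete spaces of bounded geometry are bilipschitz equivalent. As $N_v$ is homogeneous, it therefore suffices to show that $\Gamma$ is coarsely equivalent to $X_I\times\prod'N_v$.

By cocompactness of $\Gamma_I$, the group $\Gamma$ is coarsely equivalent to the product of $X_I$ with the orbit of $\Gamma$ in $\prod'_{v\in S-I}G_vo_v$. Coset representatives for the finite abelian group $Q_v=G_v/G_v^+U_v$ give a bilipschitz bijection $G_vo_v\to N_v\times Q_v$. By (SA), the orbit corresponds to $(\prod'N_v)\times Q$, where $Q$ is the image of $\Gamma$ in $\bigoplus Q_v$. The group $Q$ is an increasing union of finite groups, so it is coarsely a restricted product of finite sets $B_v$ indexed by $S-I$. Each $N_v\times B_v$ is bilipschitz equivalent to $N_v$ by \cite{Wh}, and the theorem follows. \qed

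\section{Factors in an infinite product of buildings}\label{s:3}

It remains to prove Proposition~\ref{p:factor} and Lemma~\ref{l:holes}.

\medskip\noindent\textbf{Asymptotic cones.} We fix a nonprincipal ultrafilter. A \emph{cone} will mean an asymptotic cone of a finite product of unbounded spaces $X_v$ or $Y_w$. Homology is singular homology with $\mathbb{Z}/2$ coefficients. We need the following facts from \cite[Sections 4--6]{KL}; see also \cite{Kr}. A cone $\Y$ is a complete Euclidean building whose dimension $n$ is the rank of the product, and for each $y\in\Y$:

\begin{enumerate}
\item[(B1)] The space of directions $\Sigma_y$ is a thick spherical building, of the same type as the Tits boundary of the product. Its simplices are the germs of the Weyl chambers based at $y$ and of their faces. Each of its apartments is the germ of an apartment of $\Y$.
\item[(B2)] $H_k(\Y,\Y-y)\cong\widetilde H_{k-1}(\Sigma_y)$. This group vanishes for $k\ne n$. For $k=n$ it is the group of top-dimensional simplicial cycles in $\Sigma_y$, and it is spanned by the classes $[E]$ of the apartments $E$ through $y$.
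\item[(B3)] $H_{n+1}(\Y,U)=0$ for every open set $U\se\Y$.
\end{enumerate}

\subsection{Two lemmas on local homology}

The first lemma stands in for the fact that homeomorphisms of cones preserve germs of Weyl chambers. It applies to maps that lower dimension.

\begin{lemma}\label{l:chamber}
Let $\Y$ and $\A$ be cones. Suppose that $p:\Y\to\A$ and $m:\Y\times\A\to\Y$ are continuous, and that for all $y$ and $a$,
$$p(m(y,a))=a\quad\text{and}\quad m(y,p(y))=y.$$
If $c$ is a Weyl chamber based at $y_0\in\Y$, then $p$ maps a neighborhood of $y_0$ in $c$ into a Weyl chamber based at $a_0=p(y_0)$.
\end{lemma}

\begin{proof}
Let $n=\dim\Y$ and $s=\dim\A$. For $\sigma\in H_n(\Y,\Y-y_0)$, let $\kappa(\sigma)$ be the coefficient of the germ of $c$ under (B2).

We first note that if $\kappa(\sigma)=1$, then the image of any relative cycle representing $\sigma$ contains the germ of $c$. Indeed, write $\sigma=\sum[E_j]$. An odd number of the $E_j$ contain the germ of $c$, and the others miss the interior of $c$. Singular chains are compact, so the equation $\sigma=\sum[E_j]$ persists in $H_n(\Y,\Y-y)$ for $y$ near $y_0$. If $y$ is also interior to $c$, then the right side is the nonzero class of an apartment containing $c$. So $y$ is in the image of the cycle, which is a closed set.

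Let $Z=\{y\in\Y\mid m(y,a_0)=y_0\}$. Then $m^{-1}(y_0)=Z\times\{a_0\}$, so $m$ is a map of pairs
$$(\Y,\Y-Z)\times(\A,\A-a_0)\to(\Y,\Y-y_0).$$
It has the right inverse $y\mapsto(y,p(y))$, so it is surjective on homology. By the K\"unneth theorem and (B2), there are a class $\alpha\in H_{n-s}(\Y,\Y-Z)$ and an apartment $F$ through $a_0$ with $\kappa(m_*(\alpha\times[F]))=1$. The class $m_*(\alpha\times[F])$ is represented in $p^{-1}(F)$. Hence $p$ maps the germ of $c$ into $F$.

Consider a wall of $F$ through $a_0$, bounding half-spaces $H_1$ and $H_2$. By thickness there are apartments $F_1$ and $F_2$ through $a_0$ with $F\cap F_i\se H_i$ and $[F]=[F_1]+[F_2]$. For one value of $i$ we have $\kappa(m_*(\alpha\times[F_i]))=1$, so $p$ maps the germ of $c$ into $F\cap F_i\se H_i$. Thus the image of the germ lies on one side of each of the finitely many walls of $F$ through $a_0$. Such a set lies in a Weyl chamber.
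\end{proof}

\begin{lemma}\label{l:cross}
Let $\Y$ be a cone of dimension $n$, and let $Z$ be the union of two copies of $\mathbb{R}^n$ that share only the origin. Suppose $h,h':Z\to\Y$ are injective, and $L$-bilipschitz on each copy. If for some $R>0$ we have $d(h(z),h'(z))<R/L$ whenever $|z|=R$, then $h(0)=h'(0)$.
\end{lemma}

\begin{proof}
Let $y=h(0)$, and let $B$ be the closed $R$-ball about $0$ in either copy. We first check that $h_*[B]\ne0$ in $H_n(\Y,\Y-y)$. Otherwise it vanishes in $H_n(\Y,V)$, where $V\supseteq h(\partial B)$ is the complement of a small closed ball about $y$. Extend $h^{-1}:h(B)\to B$ to a continuous map $k:\Y\to\mathbb{R}^n$. The open set $U=\Y-(\overline V\cap k^{-1}(0))$ contains $h(B)$. By excision and (B3), the group $H_n(U,U\cap V)\cong H_n(U\cup V,V)$ injects into $H_n(\Y,V)$. So $h_*[B]$ vanishes in $H_n(U,U\cap V)$. Applying $k$ gives $[B]=0$ in $H_n(\mathbb{R}^n,\mathbb{R}^n-0)$, which is false.

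The geodesic homotopy from $h$ to $h'$ keeps $\partial B$ away from $y$. So $h'_*[B]\ne0$, and therefore $y\in h'(B)$. This holds for both balls and $h'$ is injective, so $y=h'(0)$.
\end{proof}

\subsection{Embeddings at finite distance}

Any finite product of unbounded spaces $X_v$ contains maximal flats $E$ and $E'$ with disjoint visual boundaries. To see this, note that only finitely many proper parabolic subgroups contain a given maximal split torus. In each factor, translate $E$ by an element that conjugates none of these subgroups to one of them. In a cone with constant base point, $E\cup E'$ becomes a space $Z$ as in Lemma~\ref{l:cross}.

\begin{lemma}\label{l:parallel}
Suppose $X_v$ and $Y_w$ have the same positive rank. If two $(L,L)$ quasi-isometric embeddings $X_v\to Y_w$ are a finite distance apart, then that distance is bounded in terms of $L$, $v$, and $w$.
\end{lemma}

\begin{proof}
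Suppose $h_n$ and $h_n'$ are at finite distance $t_n\to\infty$. By cocompactness we may assume that they differ by at least $t_n/2$ at points of a fixed bounded set. Rescaling by $t_n$ gives bilipschitz embeddings $h,h'$ of $Z$ into a cone of $Y_w$. They are within distance $1$ of each other and $h(0)\ne h'(0)$, contrary to Lemma~\ref{l:cross}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:holes}]
After changing constants, we may measure all distances with the CAT(0) metric of $X_I$. Let $o\in X_I$ be the base point, and let $\widetilde G_I=\prod_{v\in I}\tG(K_v)$. The preimage $\widetilde\Gamma_I$ of $\Gamma_I$ in $\tG(K)$ is a lattice in $\widetilde G_I$. By strong approximation, every factor of $\widetilde G_I$ is ergodic on $\widetilde\Gamma_I\backslash\widetilde G_I$. So $\widetilde G_I$ is mixing on this space, by the Howe--Moore theorem \cite{HM}.

Let $k$ be a Haar-random element of a fixed compact identity neighborhood $\Omega\se\widetilde G_I$. We claim that for each $\varepsilon>0$ there is a constant $R_\varepsilon$ such that
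\begin{equation}\label{e:mix}
\limsup_n\ \mathrm{Prob}\big[\,d(kp_n,x_n\Gamma_Io)>R_\varepsilon\,\big]\le\varepsilon
\end{equation}
for every bounded sequence $x_n\in G_I$ and every sequence $p_n\to\infty$ in $X_I$.

We may assume that $x_n$ converges. Choose $a_n\in\widetilde G_I$ with $d(a_no,x_n^{-1}p_n)\le R_0$, where $R_0$ depends only on $X_I$. Then $x_n^{-1}kp_n$ is within $R_0$ of $(x_n^{-1}kx_n)a_no$. The densities of the random elements $x_n^{-1}kx_n\in\widetilde G_I$ converge in $L^1$, and $a_n\to\infty$. So $(x_n^{-1}kx_n)a_n$ equidistributes in $\widetilde\Gamma_I\backslash\widetilde G_I$. A compact subset of measure greater than $1-\varepsilon$ now provides $R_\varepsilon$.

Let $N\se Z$ be a finite $1/L$-net in the two spheres $|z|=4L$, and put $\varepsilon=1/(5|N|)$. It is enough to prove the lemma for $r\ge2R_\varepsilon$. Suppose that pairs $h_n,h_n'$ have $t_n=\lambda(r)\to\infty$. After translating, their domains are $\Gamma_I$ and $x_n\Gamma_I$, where
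$$d(o,x_no)\le r\quad\text{and}\quad d(h_n(1),h_n'(x_n))\ge t_n/2.$$

Represent each nonzero $z\in Z$ at scale $t_n$ by points $p_n(z)\in E\cup E'$ that tend to infinity. By \eqref{e:mix}, for large $n$ there is probability at least $1/2$ that every $kp_n(z)$ with $z\in N$ is within $R_\varepsilon$ of both $\Gamma_Io$ and $x_n\Gamma_Io$. Also by \eqref{e:mix}, for fixed $z\ne0$ and $\delta>0$, the probability that $kp_n(z)$ is within $\delta t_n$ of both orbits tends to $1$. A diagonal argument gives $k_n\in\Omega$ such that the distance from $k_np_n(z)$ to each orbit is at most $R_\varepsilon$ for $z\in N$, and is $o(t_n)$ for all $z$ in a countable dense subset of $Z$.

Evaluate $h_n$ and $h_n'$ at elements whose orbit points are nearest to $k_np_n(z)$, and rescale by $t_n$. The limits extend to $L$-bilipschitz embeddings $h,h'$ of $Z$ into a cone of $X_I$, with $d(h(0),h'(0))\ge1/2$. By the definition of $t_n$, we have $d(h(z),h'(z))\le1$ for $z\in N$. Hence $d(h(z),h'(z))\le3$ whenever $|z|=4L$. This contradicts Lemma~\ref{l:cross}.
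\end{proof}

\subsection{Cones of a uniform family}

Let $\Q$ be as in Proposition~\ref{p:factor}. We may assume that it is closed under composition on both sides with left translations. By finite generation and uniformity, we can exhaust $S$ and $T$ by large sets $S_1\se S_2\se\cdots$ and $T_1\se T_2\se\cdots$ such that
\begin{equation}\label{e:nest}
\phi(x\Gamma_{S_i})\se\phi(x)\Lambda_{T_{i+1}}\quad\text{and}\quad\phi^{-1}(y\Lambda_{T_i})\se\phi^{-1}(y)\Gamma_{S_{i+1}}
\end{equation}
for all $\phi\in\Q$ and all $x$, $y$, and $i$. Everything in this subsection is symmetric in $\Gamma$ and $\Lambda$.

There are constants $C_i$ such that for $\phi\in\Q$,
\begin{equation}\label{e:coarselip}
d_{T-T_2}(\phi(x),\phi(y))\le C_i\,d_{S-S_1}(x,y)+C_i\quad\text{if }x^{-1}y\in\Gamma_{S_i}.
\end{equation}
Indeed, the orbit of $\Gamma_{S_i}$ in $X_{S_i-S_1}$ is locally finite and coarsely dense, with stabilizer $\Gamma_{S_1}$. So $x^{-1}y$ is a product of $O(d_{S-S_1}(x,y)+1)$ elements of a fixed finite set, followed by one element of $\Gamma_{S_1}$. By \eqref{e:nest}, the last factor does not affect the coordinates outside $T_2$.

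Choose scales $t_n\to\infty$ and maps $\phi_n\in\Q$ with $\phi_n(1)=1$. Let $\X_v$ and $\Y_w$ be the resulting cones of $(X_v,o_v)$ and $(Y_w,o_w)$. We denote all base points by $o$, and we put
$$\X={\prod_{v\in S-S_1}}'\X_v,\qquad\Y={\prod_{w\in T-T_1}}'\Y_w.$$
We regard each finite subproduct as a subset through $o$. Each point of $\X$ is represented by a sequence $x_n$ in some $\Gamma_{S_i}$. For $w\notin T_2$, define $f_w:\X\to\Y_w$ by taking the limit of $\phi_n(x_n)o_w$. This is well defined by \eqref{e:coarselip}. Setting $f_w=o$ for $w\in T_2-T_1$, we obtain a map $f:\X\to\Y$. The inverses $\phi_n^{-1}$ give $g:\Y\to\X$ in the same way. Both maps preserve $o$, and they have the following properties.

\begin{enumerate}
\item[(a)] If $x$ and $x'$ agree outside $S_i$, then $f(x)$ and $f(x')$ agree outside $T_{i+1}$, and $d(f(x),f(x'))\le C_id(x,x')$ in the sum metrics.
\item[(b)] $g_v(f(x))=x_v$ for $v\notin S_3$.
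\end{enumerate}

For (a), represent $x'$ by elements of $x_n\Gamma_{S_i}$. For (b), represent $f(x)$ by elements of $\phi_n(x_n)\Lambda_{T_2}$, and note that $\phi_n^{-1}$ sends these into $x_n\Gamma_{S_3}$.

\begin{lemma}\label{l:germ}
If $w\notin T_4$, then $f_w$ maps the germ at $o$ of any Weyl chamber based at $o$ in a finite subproduct of $\X$ into a Weyl chamber of $\Y_w$ based at $o$.
\end{lemma}

\begin{proof}
We may enlarge the subproduct so that it is the product over $S_{i+1}-S_1$, where $w\in T_i$. Given $x$ in this subproduct and $a\in\Y_w$, let $y$ be $f(x)$ with its $w$-coordinate replaced by $a$. Let $m(x,a)$ agree with $x$ on $S_3$, and with $g(y)$ outside $S_3$.

By (a) and (b), the map $m$ is continuous, takes values in the subproduct, and satisfies $m(x,f_w(x))=x$. Since $f_w$ does not depend on the coordinates in $S_3$, we also have $f_w(m(x,a))=f_w(g(y))=a$. Now apply Lemma~\ref{l:chamber}.
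\end{proof}

\begin{lemma}\label{l:cone}
If $v\notin S_8$, then there is exactly one $w\notin T_5$ such that $f_w$ is nonconstant on $\X_v$. The map $f_w:\X_v\to\Y_w$ is a bilipschitz embedding, with a constant that depends only on $v$ and $\Q$. The spaces $X_v$ and $Y_w$ have the same rank.
\end{lemma}

\begin{proof}
Let $\bar f$ be $f$ with the coordinates in $T_4$ reset to $o$, and define $\bar g$ likewise. By (a) and (b), the map $\bar g\bar f$ does not change the coordinates outside $S_5$.

Let $\Sigma$ be the join of the spherical buildings at $o$ of all the factors of $\X$. Each vertex of $\Sigma$ belongs to one valuation. We consider continuous paths that start at $o$ and lie in a finite subproduct. Call a finite set of paths \emph{narrow} if initial pieces of all of them lie in a single Weyl chamber based at $o$ in a finite subproduct. By (B1), a narrow path $\gamma$ has a \emph{carrier} $V(\gamma)$: the vertex set of the smallest simplex of $\Sigma$ whose germ contains the germ of $\gamma$. A finite set of narrow paths is narrow exactly when the union of their carriers is a simplex.

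We use the same terms in $\Y$. By Lemma~\ref{l:germ}, both $\bar f$ and $\bar g$ preserve narrowness. For a vertex $\xi$, let $\gamma_\xi$ be a geodesic from $o$ in the direction $\xi$, and put $f_\#(\xi)=V(\bar f\gamma_\xi)$. Define $g_\#$ similarly. We make two observations, which also hold with $f$ and $g$ exchanged.

\medskip\noindent(i) \emph{If $i\ge4$ and $\xi$ lies outside $S_{i+1}$, then $f_\#(\xi)$ has a vertex outside $T_i$.}

Otherwise $\bar f\gamma_\xi$ is initially constant outside $T_i$. Then $\bar g\bar f\gamma_\xi$ is initially constant outside $S_{i+1}$ by (a). But it agrees with $\gamma_\xi$ there.

\medskip\noindent(ii) \emph{If $\eta\in f_\#(\xi)$, and $\zeta\in g_\#(\eta)$ lies outside $S_5$, then $\zeta=\xi$.}

Suppose $\zeta\ne\xi$. If $\zeta$ is adjacent to $\xi$, let $\zeta'\ne\zeta$ be a vertex of the same type as $\zeta$ that is adjacent to $\xi$. If not, let $\zeta'=\xi$. In both cases $\zeta'$ belongs to the same valuation as $\zeta$, the set $\{\xi,\zeta'\}$ is a simplex, and $\{\zeta,\zeta'\}$ is not. Each of the following sets is narrow because the previous one is:
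$$\{\gamma_\xi,\gamma_{\zeta'}\},\quad\{\bar f\gamma_\xi,\bar f\gamma_{\zeta'}\},\quad\{\gamma_\eta,\bar f\gamma_{\zeta'}\},\quad\{\bar g\gamma_\eta,\bar g\bar f\gamma_{\zeta'}\}.$$
The carriers of the last two paths contain $\zeta$ and $\zeta'$, a contradiction.

\medskip
Now let $v\notin S_7$, and let $\xi$ be a vertex at $v$. By (i), there are a vertex $\eta\in f_\#(\xi)$ outside $T_6$ and a vertex of $g_\#(\eta)$ outside $S_5$. By (ii) the latter is $\xi$. Then (ii) with $f$ and $g$ exchanged shows that $\eta$ is the only vertex of $f_\#(\xi)$ outside $T_5$. Call it $\eta(\xi)$.

If $\eta(\xi)$ and $\eta(\xi')$ belong to different valuations, then they span a simplex. Applying $\bar g$ shows that $\xi$ and $\xi'$ span a simplex too. Thus the valuation of $\eta(\xi)$ is constant on each component of the graph that joins nonadjacent vertices at $v$.

That graph is connected. Distinct vertices of the same type are nonadjacent, and two types that are joined in the Coxeter diagram are represented by some pair of nonadjacent vertices. The diagram is connected because $\G$ is absolutely simple. So all the vertices $\eta(\xi)$ belong to one valuation $w$.

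In other words, along each geodesic of $\X_v$ that leaves $o$ in a vertex direction, $f_w$ is the only coordinate of $f$ outside $T_5$ that is not initially constant. The same holds at every $x\in\X_v$, for some valuation $w(x)$. To see this, represent $x$ by $x_n\in\Gamma_{S_1\cup\{v\}}$ and replace $\phi_n$ by $z\mapsto\phi_n(x_n)^{-1}\phi_n(x_nz)$.

Only finitely many coordinates of $f$ vary on $\X_v$, and the direction opposite to a vertex is a vertex. So $w(x)$ is locally constant along every segment in a vertex direction, and the other coordinates outside $T_5$ are locally constant along it. Any two points of $\X_v$ are joined by a finite chain of such segments. Therefore $w(x)=w$ for all $x$, and $f_w$ is the only coordinate outside $T_5$ that varies on $\X_v$.

The map $g_v$ does not depend on the coordinates in $T_5$. So by (b), $g_v|_{\Y_w}$ is a left inverse of $f_w|_{\X_v}$. By (a), $w$ lies in a finite set determined by $v$, and both maps are Lipschitz with constants determined by $v$ and $\Q$.

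Finally, if $v\notin S_8$, then $w\notin T_7$ by (i). So what we have proved applies to $g$ on $\Y_w$. As $g_v$ is nonconstant there, it embeds $\Y_w$ in $\X_v$. Hence the two cones have the same dimension.
\end{proof}

\subsection{Proof of Proposition~\ref{p:factor}}

Fix $v\notin S_8$, choose $i$ with $v\in S_i$, and let $T(v)=T_{i+1}-T_5$. Let $L$ be the constant from Lemma~\ref{l:cone}. For $\phi\in\Q$, $x\in\Gamma$, and $w\in T(v)$, define $h^x_w:X_v\to Y_w$ by
$$h_w^x(a)=\phi(z)o_w,$$
where $z\in x\Gamma_{S_1\cup\{v\}}$ is chosen with $zo_v$ nearest to $a$. By \eqref{e:coarselip}, these maps are coarsely Lipschitz with uniform constants. For fixed $\phi$ and $w$, any two of them are a finite distance apart, again by \eqref{e:coarselip}.

Take any sequences of maps $\phi$, elements $x$, base points in $X_v$, and scales tending to infinity. After translations, the rescaled limits of the maps $h_w^x$ are maps $f_w|_{\X_v}$ as in Lemma~\ref{l:cone}. Arguing by contradiction, we obtain a constant $t_0$ with the following property. For all $\phi$ and $x$, all $a\in X_v$, and all $t\ge t_0$, the image under $h_w^x$ of the $t$-ball about $a$ has diameter at least $t/L$ for one $w\in T(v)$, and diameter less than $t/(2L)$ for all the others.

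These diameters increase with $t$, so the distinguished $w$ is the same for all radii in $[t,2t]$. Thus it is independent of $t$. Letting $t\to\infty$ shows that it is also independent of $a$ and $x$. So it depends only on $\phi$, and from now on $w$ denotes this valuation.

Every rescaled limit of maps $h^x_w$ is now nonconstant, and hence $L$-bilipschitz by Lemma~\ref{l:cone}. It follows that $d(h_w^x(a),h_w^x(b))\ge d(a,b)/(2L)$ whenever $d(a,b)$ exceeds a uniform constant. So the maps $h_w^x$ are quasi-isometric embeddings with uniform constants, between spaces of equal rank.

By Lemma~\ref{l:parallel}, every $h_w^x$ is a uniformly bounded distance from $h_w^1$. Therefore $\phi(x)o_w=h_w^x(xo_v)$ is a uniformly bounded distance from $h_w^1(xo_v)$, for all $x\in\Gamma$ and $\phi\in\Q$. This gives \eqref{e:match}. \qed

\end{document}
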